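\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\cov}{\operatorname{Cov}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\tmix}{T_{\rm mix}}

\begin{document}

\title[Pinned interfaces in dimension two and higher]
{A uniform spectral gap for pinned interfaces in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

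\begin{abstract}
The lattice free field with $\delta$--pinning, with or without a hard wall,
is the standard $(d+1)$--dimensional version of the polymer pinning model.
For $d=1$, large droplets make the dynamics of a localized polymer gapless.
We prove that for every $d\geq2$ the heat bath dynamics has a spectral gap
bounded away from zero, uniformly over all finite domains with zero boundary
conditions, in the entire localized phase. Without the wall this means every
positive pinning strength, and bounded disorder is allowed. With the wall and
$d=2$, the gap is uniformly positive if and only if the pinning strength
exceeds the wetting threshold. We deduce exponential decay of correlations
throughout the partial wetting regime, answering a question of Caputo and
Velenik for the Gaussian model. We also show that in the localized phase a
pyramid over an $L\times L$ square relaxes in a time of order exactly $L^2$.
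\end{abstract}

\maketitle

\section{Introduction}

Let $\La\subset\bbZ^d$ be finite. An \emph{interface} over $\La$ is a function
$\phi:\bbZ^d\to\bbR$ vanishing outside $\La$. Its energy is
$$
H(\phi)=\frac1{4d}\sum_{x\sim y}(\phi_x-\phi_y)^2,
$$
where each nearest neighbor edge is counted once. The \emph{pinning model} is
the probability measure
\begin{equation}\label{model}
\mu_\La(d\phi)=\frac1{Z_\La}\,e^{-H(\phi)}\prod_{x\in\La}\alpha_x(d\phi_x),
\qquad \alpha_x(dh)=dh+\e_x\,\delta_0(dh),
\end{equation}
where $\e_x>0$ is the reward for a contact at $x$. In the model \emph{with the
wall}, or wetting model, one takes instead
$$
\alpha_x(dh)=1_{\{h>0\}}\,dh+\e\,\delta_0(dh).
$$
For either model with constant reward $\e$, write $Z^\e_\La$ for the partition
function and define the free energy by
$$
F(\e)=\lim_{L\to\infty}L^{-d}\log\big(Z^\e_{\La_L}/Z^0_{\La_L}\big),
\qquad \La_L=\{1,\dots,L\}^d .
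$$
The \emph{localized phase} is the region $F(\e)>0$, which has the form $\e>\e_c$.

Much is known about these measures; see the review \cite{V06}. Without the wall
$\e_c=0$, and the covariances of the heights decay exponentially
\cite{BB,IV,BV}. With the wall, $\e_c>0$ for $d=2$ \cite{CV}, while $\e_c=0$
for $d\geq3$ \cite{BDZ,CM}. Caputo and Velenik \cite{CV} asked whether, with
the wall, a positive density of contacts implies bounded heights and
exponential decay of correlations. Velenik \cite{V09} obtained the bound on the
heights by reflection positivity. To our knowledge the decay of correlations
in the whole localized phase has remained open.

\medskip

Our subject is the heat bath dynamics: at rate one, each height is resampled
from its equilibrium law given the others. Caputo, Martinelli and Toninelli
\cite{CMT} studied this dynamics for $d=1$ and simple random walk paths, with
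the aim of finding the dynamical signature of localization. In the localized
phase they showed that the spectral gap is $O(1/L)$ and that, with the wall,
local observables relax only as a stretched exponential. Later work on the
one--dimensional dynamics includes \cite{CLMST,L,LT,Y}. The higher dimensional
models are mentioned in \cite{CMT} as a natural generalization. A diffusive
dynamics for the wetting model is constructed in \cite{FGV}, and the unpinned
two--dimensional field mixes in a time of order $L^2\log L$ \cite{GG}. We know
of no earlier volume--independent bound on the gap.

The expected behavior is suggested by the droplet heuristics of Huse and Fisher
\cite{HF}. A droplet of width and height $R$ has probability $e^{-cR^d}$ and
lifetime $R^2$, so it contributes $\exp(-ct^{d/2})$ to correlations at time $t$.
Exponential relaxation should therefore hold precisely when $d\geq2$, with
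$d=2$ a borderline case. The original prediction concerns the low temperature
Ising model in dimension $d+1$, for which we refer to \cite{BM,GG2}. The usual
routes to a uniform gap are closed here. The measure is not log--concave, and
strong mixing under arbitrary boundary conditions fails, because an interface
with high boundary values is essentially a massless field.

\subsection{Overview of the results}
We prove that for $d\geq2$ the gap is bounded below, uniformly in $\La$, in the
whole localized phase, with or without the wall. For the two--dimensional
wetting model we also bound the gap of a large square from above by a multiple
of $F(\e)$. The dynamical and the equilibrium transition thus occur at the same
point. Exponential decay of correlations and, for $d=2$, the order of the
mixing time follow.

\begin{table}[ht]
\begin{tabular}{|l|c|c|}
\hline
 & spectral gap & mixing time\\
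\hline
$d=1$, localized \cite{CMT} & $O(L^{-1})$ & between $L^2$ and $L^2\log L$\\
$d=2$, wall, $\e\leq\e_c$ & tends to $0$ & \\
$d=2$, localized & order $1$ & order $L^2$\\
$d\geq3$, localized & order $1$ & \\
\hline
\end{tabular}
\medskip
\caption{Summary for a box of side $L$. Empty entries are not studied here.}
\end{table}

The proof temporarily freezes a small random fraction of the contacts. This
device is the \emph{field dynamics} of Chen, Feng, Yin and Zhang \cite{CFYZ};
see also \cite{CE}. Where the frozen sites are dense, the dynamics forgets its
initial condition quickly. The main difficulty is to rule out slow modes
living on large holes of the frozen set. We show that the response of the
mean height to an increasing perturbation is subharmonic up to an error term,
and that its Laplacian controls the gradient of the contact density. It
follows that a hole of any size $R$ is filled with contacts, up to an error
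proportional to $R^{1-d/2}$. There is no logarithmic loss in this estimate,
which allows us to include $d=2$.

Section \ref{setup} collects the basic tools and Section \ref{results} states
the theorems. Sections \ref{cov} and \ref{perf} contain the equilibrium and
the dynamical estimates. The theorems are proved in Sections \ref{proof}
and \ref{two}.

\section{Setup and preliminaries}\label{setup}

Throughout, $d\geq2$. Except in Theorem \ref{th2} and its proof we assume the following.

\smallskip\noindent
\textbf{(L)} \emph{Numbers $0<\e_-\leq\e_+<\infty$ are given. Either there is
no wall and $\e_x\in[\e_-,\e_+]$ for all $x$, or there is a wall,
$\e\in[\e_-,\e_+]$ and $F(\e_-)>0$.}
\smallskip

\noindent
Constants $c,C>0$ may change from line to line. They depend on $d$ and
$\e_\pm$, and never on $\La$. We write $\mu=\mu_\La$. Note that
$\mu^x:=\mu(\cdot\,|\,\phi_x=0)=\mu_{\La\setminus\{x\}}$ again satisfies (L).

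Let $|x|$ be the sup norm and $B(x,R)=\{y\in\bbZ^d:|y-x|\leq R\}$. A site is
even or odd according to the sum of its coordinates. Set
$$
\bar\phi_x=\frac1{2d}\sum_{y\sim x}\phi_y,\quad
\Delta\phi_x=\bar\phi_x-\phi_x,\quad
I_x=1_{\{\phi_x=0\}},\quad \si_x=\operatorname{sgn}\phi_x\in\{-1,0,1\},
$$
and let $\cZ=\cZ(\phi)=\{x\in\bbZ^d:\phi_x=0\}$. We denote by $\bP_x$ the law of
simple random walk from $x$, by $\tau=\tau_\La$ its exit time from $\La$, by
$p_m$ the $m$--step kernel killed at $\tau$, and by $G_\La=\sum_{m\geq0}p_m$ the
Green function. The maximum principle states that if $u=0$ off $\La$ and
$-\Delta u\leq g$ on $\La$, then $u\leq G_\La g$.

\subsection{Some equilibrium properties}
Every measure of the form \eqref{model}, with arbitrary one--site measures,
satisfies the FKG inequality: increasing functions are nonnegatively
correlated \cite{P}. This applies in particular after conditioning some
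heights to lie in given intervals. With the wall, $\mu_\La$ is stochastically
increasing in $\La$, also for $\e=0$.

Let $Q_x$ be the conditional expectation given $(\phi_y)_{y\neq x}$, for
$x\in\La$. The conditional law of $\phi_x$ is $q_s$ with $s=\bar\phi_x$, where
$q_s(dh)\propto e^{sh-h^2/2}\alpha_x(dh)$. Let $m(s)$ be the mean of $q_s$, so
that $m'(s)$ is its variance. Put $b=1/\e$ with the wall, $b=0$ without it, and
\begin{equation}\label{zeta}
\zeta_x=(\phi_x-\bar\phi_x)(1-I_x)-bI_x=-\Delta\phi_x+I_x(\bar\phi_x-b).
\end{equation}
The integral of $(h-s)e^{sh-h^2/2}$ equals $1$ over $(0,\infty)$ and $0$ over
$\bbR$. Hence $Q_x\zeta_x=0$.

The law $q_s$ is a mixture of $\delta_0$ and of a Gaussian $N(s,1)$, the latter
conditioned to be positive if there is a wall. The atom has mass at most
$Ce^{-s^2/2}$, unless there is a wall and $s<0$, in which case $q_s$ is
dominated by $q_0$. So $m'$ is bounded. Also, $\zeta_x$ has uniformly Gaussian
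conditional tails, since $\bar\phi_x\geq0$ with the wall. Thus there is
$K=K(\e_\pm)$ such that
\begin{equation}\label{K}
m'(s)\leq K,\qquad Q_xe^{a\zeta_x}\leq e^{Ka^2/2}\qquad(s,a\in\bbR).
\end{equation}
This does not use $F(\e_-)>0$. Without the wall we also have $m'\geq c$.

\begin{Lemma}\label{eq}
\emph{(a)} The set $\cZ$ stochastically dominates Bernoulli site percolation
with parameter $p=1-e^{-F(\e_-)}$, and $p>0$.

\emph{(b)} $\mu(|\phi_x|^j)\leq C_j$ for all $j\geq1$. Without the wall,
$\sum_y\cov(\phi_x,\phi_y)\leq C$.

\emph{(c)} For $x\in\La$ one has $\mu^x(\bar\phi_x)\leq b$, with equality if
there is no wall.
\end{Lemma}

\begin{proof}
(a) We follow an argument of Liggett and Steif \cite{LS}. Given
$\cZ\setminus\{x\}$, the odds of $x\in\cZ$ are $\e_xZ^0_{D\setminus\{x\}}/Z^0_D$,
where $D=\{x\}\cup(\La\setminus\cZ)$. The ratio of partition functions is the
density at $0$ of $\phi_x$ for the unpinned field in $D$. Without the wall it
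is $(2\pi G_D(x,x))^{-1/2}$. With the wall it is the mean of the decreasing
function $(\int_0^\infty e^{h\bar\phi_x-h^2/2}dh)^{-1}$. In both cases it
decreases with $D$. By Holley's inequality, the conditional law of $\cZ$ given
its trace on any set is increasing in that trace and in the rewards.

For constant reward $\e_-$, let $p(\La,x)$ be the probability of $x\in\cZ$
given that no lexicographically earlier site of $\La$ is in $\cZ$. It is
translation covariant and decreasing in $\La$. So it decreases to a constant
$p<1$ as $\La\uparrow\bbZ^d$. Revealing the sites in lexicographic order gives
the domination. Since $Z^0_\La/Z^{\e_-}_\La=\prod_{x\in\La}(1-p(\La,x))$, the
limit $F(\e_-)$ exists and equals $-\log(1-p)$.

It remains to recall why $F>0$ without the wall. Tile $\La_L$ by cubes of
side $\ell$ and pin one site in each, in lexicographic order of the cubes.
Each new site has variance at most $C\ell$, being within distance $2\ell$ of
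an earlier one or of $\La_L^c$. Summing over the choices of sites,
$Z^\e_{\La_L}/Z^0_{\La_L}\geq(c\,\e\,\ell^{d-1/2})^{(L/\ell)^d}$. Now take $\ell$ large.

(b) Condition on $D=\La\setminus\cZ$. For $x\in D$, the conditional $L^j$ norm of
$\phi_x-\bar\phi_x$ is at most $C_j$. By the triangle inequality and the maximum
principle, that of $\phi_x$ is at most $C_jG_D1(x)$. Without the wall the
conditional law is centered Gaussian with covariance $G_D$. It therefore
suffices to bound all moments of $\tau_D$ under $\mu\otimes\bP_x$. In $m$ steps the
walk visits at least $m^{1/3}$ sites, except with probability $Ce^{-cm^{1/3}}$.
By (a), $\mu\otimes\bP_x(\tau_D>m)\leq Ce^{-cm^{1/3}}$.

(c) Without the wall use the symmetry $\phi\to-\phi$. With the wall let
$h^\La_x=\mu_\La(\phi_x)$. Taking expectations in \eqref{zeta},
$$
\Delta h^\La_x=\mu_\La(I_x)\big(\mu_{\La\setminus\{x\}}(\bar\phi_x)-b\big).
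$$
As $\La\uparrow\bbZ^d$, $h_x^\La$ increases to $\sup_\La h^\La_x$, which is finite
by (b) and independent of $x$. So the left side tends to $0$. Since
$\mu_\La(I_x)\geq p$, the quantity $\mu_{\La\setminus\{x\}}(\bar\phi_x)$, which
increases with $\La$, has limit $b$.
\end{proof}

\subsection{The Markov chain}
The heat bath dynamics has generator $\sum_{x\in\La}(Q_x-1)$ and semigroup $P_t$.
We shall also use the \emph{half--steps} $Q_{\rm e}$ and $Q_{\rm o}$, which resample
all even, respectively all odd, sites of $\La$. They are orthogonal projections
in $L^2(\mu)$. The \emph{sweep} $S=Q_{\rm e}Q_{\rm o}Q_{\rm e}$ is self--adjoint, with
$0\leq S\leq1$. We realize $S^m=Q_{\rm e}(Q_{\rm o}Q_{\rm e})^m$ by $2m+1$ half--steps.

\subsubsection{Coupling and monotonicity}
We use the Poisson coupling described in \cite{AS}. To each update at $x$
attach an independent Poisson process on $\bbR\times(0,\infty)$ of intensity
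$\alpha_x(dh)\,du$. If $\bar\phi_x=s$, the new height $X_s$ is the first
coordinate of the point $(h,u)$ that minimizes $u\,e^{h^2/2-sh}$. It has law
$q_s$. Comparing minimizers gives $(s-s')(X_s-X_{s'})\geq0$. Thus copies driven by
the same noise stay ordered, and each $Q_x$ preserves increasing functions.

Let $g,g'$ be the densities of $q_s,q_{s'}$ with respect to $\alpha_x$. The two
minimizers coincide with probability
$$
\int\Big[\int\Big(\frac{g(h')}{g(h)}\vee\frac{g'(h')}{g'(h)}\Big)\alpha_x(dh')\Big]^{-1}\alpha_x(dh)
\geq\frac{\int g\wedge g'\,d\alpha_x}{\int g\vee g'\,d\alpha_x}.
$$
Consequently
\begin{equation}\label{coal}
\bbP(X_s\neq X_{s'})\leq\int|g-g'|\,d\alpha_x\leq\sqrt K\,|s-s'| .
\end{equation}

\subsubsection{Spectral gap and mixing time}
Set
$$
\cE(f,f)=\sum_{x\in\La}\mu\big[(f-Q_xf)^2\big],\qquad
\gap(\La)=\inf_{f}\frac{\cE(f,f)}{\var(f)},
$$
the infimum being over nonconstant $f\in L^2(\mu)$. Since heights are unbounded,
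a mixing time needs a restriction on the initial condition. In analogy with
the maximal path of \cite{CMT}, let $\wedge_x=\operatorname{dist}(x,\La_L^c)$ be the
pyramid over $\La_L$, and define
$$
\tmix=\inf\Big\{t:\ \sup_{|\xi|\leq\wedge}\|P_t(\xi,\cdot)-\mu_{\La_L}\|_{\rm var}\leq1/e\Big\},
$$
where $\xi\geq0$ if there is a wall.

\subsection{A first argument}
For an increasing $f\in L^2(\mu)$ and $x\in\bbZ^d$, define
$$
v_x=\cov(f,\phi_x),\quad w_x=\cov_{\mu^x}(f,\bar\phi_x),\quad
r_x=\mu^x(f),\quad e_x=\mu(f\zeta_x),
$$
with $e_x=0$ for $x\notin\La$. By FKG, $v\geq0$ and $w\geq0$. If $f$ does not
depend on $\phi_x$, then $e_x=0$. We write $\|e\|$ for the $\ell^2$ norm of $e$.

When $f$ is a probability density, $v$ is the excess height of the measure
$f\mu$, and $r$ is its contact density relative to that of $\mu$. One may think of $w$ as
the excess force exerted by the substrate, and of $\|e\|$ as a measure of how far
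$f\mu$ is from being stationary. The next lemma is a counterpart of the
extension of Wilson's argument \cite{W} given in \cite[Section 4]{CMT}.

\begin{Lemma}\label{force}
For every increasing $f\in L^2(\mu)$ and every $x\in\bbZ^d$,
$$
p\,w_x\leq\Delta v_x+e_x .
$$
\end{Lemma}

\begin{proof}
If $x\notin\La$, then $w_x=\Delta v_x$. If $x\in\La$, then by \eqref{zeta}
$$
\Delta v_x+e_x=\cov\big(f,I_x(\bar\phi_x-b)\big)
=\mu(I_x)\Big[w_x+\big(\mu^x(\bar\phi_x)-b\big)\big(r_x-\mu(f)\big)\Big].
$$
Without the wall the last product vanishes. With the wall both of its factors
are nonpositive, by Lemma \ref{eq}(c) and FKG.
\end{proof}

\section{Main results}\label{results}

\subsection{Spectral gap}

\begin{Theorem}\label{th1}
Let $d\geq2$ and assume \emph{(L)}. There is $\gamma=\gamma(d,\e_-,\e_+)>0$ such that
$$
\gap(\La)\geq\gamma\qquad\text{for every finite }\La\subset\bbZ^d .
$$
In particular this holds with the wall for every $\e>\e_c$, and without the
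wall for every $\e>0$.
\end{Theorem}

Hence $\var(P_tf)\leq e^{-2\gamma t}\var(f)$ in every volume, in contrast with the
stretched exponential relaxation found in \cite{CMT} for $d=1$. The next result
shows that the assumption cannot be weakened.

\begin{Theorem}\label{th2}
Let $d=2$, with the wall. For every $\e>0$,
$$
\limsup_{L\to\infty}\gap(\La_L)\leq C(\e)F(\e),
$$
where $C(\cdot)$ is bounded on compact subsets of $(0,\infty)$. Consequently
$\inf_\La\gap(\La)>0$ if and only if $\e>\e_c$.
\end{Theorem}

\subsection{Mixing time}

\begin{Theorem}\label{th3}
Let $d=2$ and assume \emph{(L)}. Then $cL^2\leq\tmix\leq CL^2$ for all large $L$.
\end{Theorem}

\subsection{Decay of correlations in the localized phase}

\begin{Theorem}\label{th4}
Let $d\geq2$ and assume \emph{(L)}. If $f,g\in L^2(\mu_\La)$ depend on the heights
in two sets at distance $\ell$ from each other, then
$$
|\cov(f,g)|\leq Ce^{-c\ell}\sqrt{\var(f)\var(g)} .
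$$
The constants depend neither on $\La$ nor on the two sets.
\end{Theorem}

\section{Covariance estimates}\label{cov}

Part (b) of the next lemma says that the contact density can vary only where
the substrate exerts a force. It is a microscopic analogue of the fact that,
in the free boundary problem of Alt and Caffarelli \cite{AC}, the Laplacian of
a solution controls the perimeter of its zero set. A superscript $x$ indicates
a quantity computed under $\mu^x$.

\begin{Lemma}\label{grad}
Let $f\in L^2(\mu)$ be increasing and let $x,y\in\bbZ^d$. Then

\emph{(a)} $|\cov(f,I_y)|\leq\cov(f,\si_y)\leq2v_y$;

\emph{(b)} $|r_x-r_y|\leq C(w_x+w_y)$ if $x\sim y$;

\emph{(c)} $w^x_y\leq w_y/p$.
\end{Lemma}

\begin{proof}
(a) We may assume $y\in\La$. The first bound holds because $\si_y\pm I_y$ are
increasing. For the second, let $a=\mu(|\phi_y|\,|\,\phi_y\neq0)$. The form of
$q_s$ gives $a\geq\sqrt{2/\pi}>1/2$. Write
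$$
\phi_y=a\si_y+(\phi_y-a)1_{\{\phi_y>0\}}+(\phi_y+a)1_{\{\phi_y<0\}} .
$$
The last two terms are centered (by symmetry if there is no wall). So their
covariances with $f$ equal $\mu(\pm\phi_y>0)\cov(f,\phi_y\,|\,{\pm\phi_y>0})\geq0$.

(b) By (a) applied to $\mu^x$,
$$
|r^x_y-r_x|=\frac{|\cov_{\mu^x}(f,I_y)|}{\mu^x(I_y)}\leq\frac2p\,v^x_y\leq\frac{4d}p\,w_x .
$$
Exchange $x$ and $y$, and note that $r^x_y=\mu(f\,|\,\phi_x=\phi_y=0)=r^y_x$.

(c) Decompose $\cov_{\mu^y}(f,\bar\phi_y)$ according to the value of $\si_x$. By
FKG, the conditional covariances are nonnegative and the conditional means of
$f$ and $\bar\phi_y$ increase with $\si_x$. Hence $w_y\geq\mu^y(I_x)\,w^x_y$.
\end{proof}

\begin{Proposition}\label{chi}
There is $\chi=\chi(d,\e_\pm)<\infty$ such that $\sum_y\cov(\si_x,\si_y)\leq\chi$
for all $\La$ and $x$.
\end{Proposition}

\begin{proof}
Without the wall, two applications of Lemma \ref{grad}(a) give
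$\cov(\si_x,\si_y)\leq4\cov(\phi_x,\phi_y)$, and we use Lemma \ref{eq}(b).

With the wall, take $x=0$ and $f=\si_0$, so that $e_y=0$ for $y\neq0$. Put
$u_y=\mu(f)-r_y\in[0,1]$. This function vanishes off $\La$, and
$\cov(f,\si_y)=\mu(I_y)u_y\leq u_y$. The variable $g=\mu(f\,|\,\phi_y)-r_y$ takes
values in $[0,1]$ and has mean $u_y$. Therefore, for every $M>0$,
$$
v_y\leq\mu(g\phi_y)\leq Mu_y+\mu\big((\phi_y-M)_+\big)\leq Mu_y+CM^{-d-1}.
$$
For an integer $R\geq4$ let $U(R)=\sum_{R<|y|\leq2R}u_y$. Choose $\psi\geq0$ with
$\psi=0$ for $|y|\leq R+1$, $\psi=1$ for $|y|\geq2R$, and $|\Delta\psi|\leq CR^{-2}$.
Summing Lemma \ref{force} against $\psi$,
$$
p\sum_{|y|>2R}w_y\leq\sum_yv_y\Delta\psi_y\leq CR^{-2}\big(MU(R)+R^dM^{-d-1}\big).
$$
Join each $y$ with $2R<|y|\leq4R$ to infinity by an outward coordinate ray that
stays in $\{|\cdot|>2R\}$. Each edge lies on at most $2R$ of these rays. Summing
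Lemma \ref{grad}(b) along them gives
$$
U(2R)\leq CR\sum_{|y|>2R}w_y\leq C_0\frac MR\,U(R)+CR^{d-1}M^{-d-1}.
$$
With $M=R/(2C_0)$ we obtain $U(2R)\leq\frac12U(R)+CR^{-2}$. Hence
$\sum_{j\geq2}U(2^j)\leq C$.
\end{proof}

If $g\pm h$ and $g'\pm h'$ are all increasing, then FKG gives
$|\cov(h,h')|\leq\cov(g,g')$. It follows that
\begin{equation}\label{chi2}
\sum_y|\cov(I_x,I_y)|\leq\chi,\qquad
\sum_y\cov\big(1_{\{\phi_x>0\}},1_{\{\phi_y>0\}}\big)\leq\chi .
\end{equation}
From now on a \emph{density} is a bounded function $f\geq0$ with $\mu(f)=1$.

\begin{Lemma}\label{local}
For every $\delta>0$ there are $\ell_\delta,C_\delta$ such that, for every
increasing density $f$ and every $y$,
$$
\cov\big(f,1_{\{\phi_y>0\}}\big)\leq\delta+C_\delta\Big(|1-r_y|+\sum_{z\in B(y,\ell_\delta)}w_z\Big).
$$
\end{Lemma}

\begin{proof}
With the wall the left side equals $\mu(I_y)(1-r_y)$. Without the wall it
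equals $\frac12\mu(f\si_y)+\frac12\mu(I_y)(1-r_y)$, and we must bound
$\mu(f\si_y)$. Fix $\ell\geq1$ and put
$$
B=B(y,\ell),\qquad W=|1-r_y|+\sum_{z\in B}w_z,\qquad
J=\frac1{|B|}\sum_{x\in B}\frac{I_x}{\mu(I_x)} .
$$
By Cauchy--Schwarz, $\mu(f\si_y)\leq\mu(f\si_yJ)+\mu(f(1-J)^2)^{1/2}$.

Consider the second term. For $x,x'\in B$, sum Lemma \ref{grad}(b) along
paths in $B$, first for $\mu$ and then for $\mu^x$. Together with Lemma
\ref{grad}(c), this gives $|1-r_x|\leq CW$ and $|r_x-r^x_{x'}|\leq CW$. Since
$\mu(fI_x)=r_x\mu(I_x)$ and $\mu(fI_xI_{x'})=r^x_{x'}\mu(I_xI_{x'})$, expanding
the square and using \eqref{chi2} yields
$$
\mu\big(f(1-J)^2\big)\leq\var(J)+CW\leq C\ell^{-d}+CW .
$$

For the first term, symmetry and Lemma \ref{grad}(a) give
$$
\mu(f\si_yJ)=\frac1{|B|}\sum_{x\in B}\cov_{\mu^x}(f,\si_y)\leq2\max_{x\in B}v^x_y .
$$
If $z\in\La\setminus\{x\}$ and $z'\sim z$, then
\begin{equation}\label{harn}
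v^x_z\geq\cov_{\mu^x}\big(f,m(\bar\phi_z)\big)\geq c\,v^x_{z'} .
\end{equation}
The first inequality holds because $f$ and $\phi_z$ are nonnegatively
correlated given the other heights. The second follows from $m'\geq c$ and FKG.
Follow a shortest path from $y$ to $x$ until its first site $z_*$ outside
$\La\setminus\{x\}$. If $z_*=y$, then $v^x_y=0$. Otherwise, apply \eqref{harn} along
the path up to the site preceding $z_*$, and then Lemma \ref{grad}(c). This gives
$v^x_y\leq C^\ell w^x_{z_*}\leq C^\ell W/p$.

We have shown that $\mu(f\si_y)\leq C^\ell W+C\ell^{-d/2}+C\sqrt W$. Take $\ell$ large and
use $C\sqrt W\leq\delta+C^2W/\delta$.
\end{proof}

\section{Relaxation in a perforated domain}\label{perf}

Fix $\beta\in(0,1)$. In this section constants may also depend on $\beta$. A cube
$B$ is \emph{anchored} for $\La$ if $|B\setminus\La|\geq\beta|B|$. For an integer
$R\geq2$, we call $\La$ \emph{$R$--regular} if $B(x,R')$ is anchored whenever
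$R'\in\{R,2R,4R,\dots\}$ and $|x|\leq(R')^5$.

A walk from $x$ is at any prescribed site of $B(x,R)$, at time $dR^2$ or $dR^2+1$,
with probability at least $cR^{-d}$. Hence
\begin{equation}\label{kill}
B(x,R)\text{ anchored}\quad\Longrightarrow\quad\bP_x(\tau\leq dR^2+1)\geq c .
\end{equation}

\subsection{A static estimate}

\begin{Lemma}\label{static}
Let $R\geq2$, let $\La$ be $2R$--regular, and let $|z|\leq R^5$. For every increasing
density $f$,
\begin{equation}\label{st1}
\sum_{x\in B(z,5R)}v_x\leq CR^{2+d/2}\|e\| .
\end{equation}
Moreover, if $\delta>0$ and $R\geq\ell_\delta$, then
\begin{equation}\label{st2}
\frac1{|B(z,R)|}\sum_{y\in B(z,R)}\cov\big(f,1_{\{\phi_y>0\}}\big)
\leq\delta+C_\delta\,R^{1-d/2}\|e\| .
\end{equation}
\end{Lemma}

\begin{proof}
Let $B'=B(z,5R)$. A walk started in $B'$ stays in $B(0,2R^5+m)$ for $m$ steps.
The smallest $R'\in\{2R,4R,\dots\}$ with $(R')^5\geq2R^5+m$ satisfies
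$R'\leq C\max(R,m^{1/5})$. Applying \eqref{kill} repeatedly at scale $R'$,
$$
\bP_x(\tau>m)\leq C\exp\big(-c\min(mR^{-2},m^{3/5})\big),\qquad x\in B'.
$$
Since $p_m$ is symmetric and $0\leq p_m1_{B'}\leq1$, we have
$\|p_m1_{B'}\|^2\leq\sum_{x\in B'}\bP_x(\tau>m)$. Taking square roots and summing
over $m$ gives $\|G_\La1_{B'}\|\leq CR^{2+d/2}$. Lemma \ref{force} and the maximum
principle give $v\leq G_\La e$. Now \eqref{st1} follows from Cauchy--Schwarz.

Next let $B=B(z,2R)$. Choose $0\leq\psi\leq1$ equal to $1$ on $B$ and to $0$ off
$B(z,4R)$, with $|\Delta\psi|\leq CR^{-2}$. By Lemma \ref{force} and \eqref{st1},
$$
p\sum_{x\in B}w_x\leq\sum_xv_x\Delta\psi_x+\sum_x\psi_xe_x\leq CR^{d/2}\|e\| .
$$
The cube $B$ is anchored and $r=1$ off $\La$. The $\ell^1$ Poincar\'e inequality in
a cube and Lemma \ref{grad}(b) therefore give
$$
\sum_{x\in B}|1-r_x|\leq\frac1{\beta|B|}\sum_{x,y\in B}|r_x-r_y|
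\leq CR\sum_{x\in B}w_x\leq CR^{1+d/2}\|e\| .
$$
Averaging Lemma \ref{local} over $y\in B(z,R)$ proves \eqref{st2}.
\end{proof}

\subsection{From the static estimate to the dynamics}
Operator norms below are in $L^2(\mu)$, and functions act by multiplication.

\begin{Lemma}\label{tilt}
Let $U$ be an increasing event that depends only on the odd heights. For
$\kappa>0$, let $\omega$ be the supremum of $\mu(f1_U)$ over increasing densities
$f$ with $\|e\|^2\leq4K\kappa$. Then, for all $m\geq1$,
$$
\|S^m1_U\|^2\leq\omega+\frac1{\kappa m}.
$$
\end{Lemma}

\begin{proof}
Let $\bbP$ be the law of the stationary chain $(\phi^j)_{0\leq j\leq2N+1}$ in which
the step $2i\to2i+1$ resamples the even sites and the step $2i-1\to2i$ resamples
the odd ones. Put
$$
V=\sum_{i=1}^N1_U(\phi^{2i}),\qquad d\bbQ=\frac{e^{\kappa V}}{\bbE e^{\kappa V}}\,d\bbP .
$$
The relative entropy of $\bbQ$ with respect to $\bbP$ is at most $\kappa N$. Let $f_i$
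be the density, with respect to $\mu$, of $\phi^{2i}$ under $\bbQ$. By the Markov
property, $f_i$ is a product of three positive factors coming from the past, the
present and the future. Each is increasing, because the chain and its time
reversal are monotone. So $f_i$ is an increasing density.

For real numbers $a_{i,x}$, with $1\leq i\leq N$ and $x\in\La$ odd, successive
conditioning and \eqref{K} give
$$
\bbE\exp\Big(\sum a_{i,x}\zeta_x(\phi^{2i})\Big)\leq\exp\Big(\frac K2\sum a_{i,x}^2\Big).
$$
By the entropy inequality,
$\sum a_{i,x}e_x(f_i)\leq\kappa N+\frac K2\sum a_{i,x}^2$. The choice
$a_{i,x}=e_x(f_i)/K$ shows that $\sum_i\sum_{x\text{ odd}}e_x(f_i)^2\leq2K\kappa N$. In the
time--reversed chain it is the even sites that have just been resampled at
time $2i$, so the same bound holds for even $x$. By convexity,
$f=N^{-1}\sum_if_i$ satisfies $\|e\|^2\leq4K\kappa$. Since relative entropy is nonnegative,
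$$
\log\bbE e^{\kappa V}\leq\kappa\,\bbE_\bbQ V=\kappa N\mu(f1_U)\leq\kappa N\omega .
$$

Let $g=e^{\kappa1_U/2}\geq1$ and let $M=gSg$, a nonnegative self--adjoint operator that
preserves positivity. On functions of the odd heights, $S$ coincides with the
two--step transition operator $Q_{\rm e}Q_{\rm o}$, and it maps this class of functions to
itself. Hence $\bbE e^{\kappa V}=\langle g,M^{N-1}g\rangle$. For bounded $u$ with $\mu(u^2)=1$,
the spectral theorem and Jensen's inequality give
$$
\langle u,Mu\rangle^{N-1}\leq\langle u,M^{N-1}u\rangle\leq\|u\|_\infty^2\,e^{\kappa N\omega}.
$$
Letting $N\to\infty$ we find $\|S^{1/2}g^2S^{1/2}\|=\|M\|\leq e^{\kappa\omega}$. As quadratic forms, this reads
$$
(e^\kappa-1)\,S^{1/2}1_US^{1/2}\leq(e^{\kappa\omega}-1)+(1-S).
$$
Since $e^{\kappa\omega}-1\leq\omega(e^\kappa-1)$, it follows that
$S^m1_US^m\leq\omega+\kappa^{-1}(1-S)S^{2m-1}$. Finally, $(1-S)S^{2m-1}\leq1/m$.
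\end{proof}

For a large integer $n$ put $h_n=e^{\sqrt n}$. Let $U_{z,R}$ be the event that at most
a fraction $p/2$ of the odd sites of $B(z,R)$ belong to $\cZ$. Let $U_*$ be the
event that $|\phi_y|>h_n$ for some odd $y\in B(0,2n^4)$. The essential point of the
next proposition is that the number $n^3$ of sweeps does not depend on $R$.

\begin{Proposition}\label{key}
There is a sequence $\delta_n\to0$, depending only on $d,\e_\pm,\beta$, such that:

\emph{(a)} if $R\geq n$, $\La$ is $2R$--regular and $|z|\leq R^5$, then
$\|S^{n^3}1_{U_{z,R}}\|\leq\delta_n$;

\emph{(b)} if $\La$ is $n$--regular, then $\|S^{n^3}1_{U_*}\|\leq\delta_n$.
\end{Proposition}

\begin{proof}
We apply Lemma \ref{tilt} with $\kappa=1/n$ and $m=n^3$. Note that
$\|S^m1_U\|=\|1_US^m\|$ is monotone and subadditive in $U$.

(a) Let $X^\pm$ be the average of $1_{\{\pm\phi_y>0\}}-\mu(\pm\phi_y>0)$ over the odd
sites of $B(z,R)$. Since $\mu(I_y)\geq p$, we have $X^++X^-\geq p/2$ on $U_{z,R}$.
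With the wall $X^-=0$, and without it $X^-$ is the mirror image of $X^+$. So it
suffices to treat the increasing event $U=\{X^+\geq p/4\}$.

Let $f$ be an increasing density with $\|e\|^2\leq4K/n$. The negative part $(X^+)_-$ is
decreasing, so by FKG
$$
\frac p4\,\mu(f1_U)\leq\mu(fX^+)+\mu\big(f\,(X^+)_-\big)\leq\mu(fX^+)+\var(X^+)^{1/2}.
$$
At least a third of the sites of a cube are odd. By \eqref{st2} and \eqref{chi2},
for $n\geq\ell_\delta$ the right side is at most
$$
3\delta+C_\delta R^{1-d/2}n^{-1/2}+CR^{-d/2}.
$$
Because $d\geq2$, this tends to $3\delta$ as $n\to\infty$, uniformly in $R\geq n$. Since
$\delta$ is arbitrary, (a) follows.

(b) By symmetry it suffices to treat the event $U$ that $\phi_y>h_n$ for some odd
$y\in B(0,2n^4)$. Let $f$ be as above. Since $\phi_y-(\phi_y)_+$ is increasing,
$\mu(f\,(\phi_y)_+)\leq\mu(|\phi_y|)+v_y$. By \eqref{st1} with $R=n$ and $z=y$, this is at most
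$Cn^{2+d/2}$. Hence $\mu(f1_U)\leq Cn^{4d+2+d/2}/h_n\to0$.
\end{proof}

\subsection{Loss of memory in the absence of holes}

\begin{Lemma}\label{forget}
Let $n$ be large and $\La\subset B(0,2n^4)$. Suppose that $B(x,n)$ is anchored for
every $x\in\La$. Take two configurations whose odd heights are at most $h_n$ in
absolute value. After $n^3$ sweeps with the same noise they coincide with
probability at least $1-e^{-cn}$.
\end{Lemma}

\begin{proof}
The initial even heights are overwritten at once, so we may set them to $0$.
Let $\nu^+=\mu(\cdot\,|\,\phi\geq h_n\text{ on }\La)$. Let $\nu^-$ be its mirror image if there
is no wall, and $\mu(\cdot\,|\,\phi\equiv0)$ otherwise. The copies $\phi^\pm$ started from
$\nu^\pm$ enclose the two given ones. Let $u^j_x$ be the mean of $\phi^+_x-\phi^-_x$ after
$j$ half--steps.

Under $\nu^+$, the conditional mean of $\phi_x-h_n$ given the other heights is at most
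$(\bar\phi_x-h_n)_++1$. The maximum principle, applied to $x\mapsto\nu^+((\phi_x-h_n)_+)$,
and \eqref{kill} give $\nu^+(\phi_x)\leq h_n+Cn^2$. Thus $u^0\leq4h_n$.

After $j$ half--steps, $\phi^+$ has an increasing density $f^+_j$ and $\phi^-$ has a
decreasing density $f_j^-$. Neither depends on the heights just resampled. Apply
Lemma \ref{force} to $f_j^+-f_j^-$. At each site $x$ just resampled we have $e_x=0$, and so
$u^j_x\leq\bar u^{j}_x=\bar u^{j-1}_x$. Iterating and using \eqref{kill},
$$
u^j_x\leq4h_n\,\bP_x(\tau>j-1)\leq Ch_ne^{-cj/n^2}.
$$
This is at most $e^{-cn}$ for $j\geq2n^3-1$. Every site is resampled in one of the last
two half--steps. Now use \eqref{coal} and a union bound.
\end{proof}

\section{Proof of Theorem \ref{th1} and Theorem \ref{th4}}\label{proof}

\subsection{An auxiliary chain}
Clearly $F((1-\theta)\e)\geq F(\e)+\log(1-\theta)$. We can thus fix $\theta_0\in(0,1)$ such
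that (L) still holds with $(1-\theta_0)\e_-$ in place of $\e_-$. From now on $p$, $\chi$ and all
other constants refer to this enlarged range of rewards. Fix
\begin{equation}\label{theta}
\theta\in(0,\theta_0]\ \text{ with }\ \theta\,(3\chi/p+1)\leq\tfrac12,\qquad\beta=p\,\theta/12 .
\end{equation}
The integer $n$ will be chosen large at the end, independently of $\La$.

A \emph{round} started at $\phi$ has two stages.
\begin{itemize}
\item Put each site of $\cZ(\phi)\cap\La$ in a set $A$, independently with probability $\theta$.
\item Perform $n^3$ sweeps for the measure $\mu_{[A]}$, defined as the model in
$\La\setminus A$ with rewards $(1-\theta)\e_x$. Denote the sweep operator by $S_A$.
\end{itemize}
If $\phi$ has law $\mu$, then its conditional law given $A$ is exactly $\mu_{[A]}$. So the
transition operator $T$ of a round satisfies
$$
\langle g,Tf\rangle_\mu=\bbE\,\langle g,S_A^{n^3}f\rangle_{\mu_{[A]}},
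$$
where $\bbE$ averages over $A$. In particular $T$ is self--adjoint and $0\leq T\leq1$.
Different copies are coupled by using the same coins in the first stage and the same
Poisson processes in the second. In one round, information travels a distance
at most $2n^3+1$.

\begin{Lemma}\label{comp}
For every $f\in L^2(\mu)$, $\ \langle f,(1-T)f\rangle_\mu\leq3n^3\,\cE(f,f)$.
\end{Lemma}

\begin{proof}
In $L^2(\mu_{[A]})$ we have $1-S_A^{n^3}\leq n^3(1-S_A)$ and
\begin{align*}
\langle f,(1-S_A)f\rangle&=\|(1-Q_{\rm e})f\|^2+\|(1-Q_{\rm o})Q_{\rm e}f\|^2\\
&\leq3\|(1-Q_{\rm e})f\|^2+2\|(1-Q_{\rm o})f\|^2 .
\end{align*}
One--site projections of the same parity commute, so
$1-Q_{\rm e}\leq\sum_{x\text{ even}}(1-Q_x)$, and likewise for $Q_{\rm o}$. Averaging over $A$,
$$
\langle f,(1-T)f\rangle_\mu\leq3n^3\sum_{x\in\La}\bbE\var\big(f\,|\,A,(\phi_y)_{y\neq x}\big).
$$
Removing $A$ from the conditioning can only increase the right side.
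\end{proof}

We call a pair $(\phi,A)$ \emph{good at $0$} if $\La\setminus A$ is $n$--regular and
$\phi\notin U_*$, and \emph{bad at $0$} otherwise. The same notions at $z\in\bbZ^d$ are
defined by translation. Let $T_z$ be the transition operator of a round, killed
if the pair obtained in the first stage is bad at $z$.

\begin{Lemma}\label{bad}
$\|T_z\|\to0$ as $n\to\infty$, uniformly in $\La$ and $z$.
\end{Lemma}

\begin{proof}
Take $z=0$. We attach an event $U_A$ to each $A$. If $\La\setminus A$ is $n$--regular, let
$U_A=U_*$. Otherwise let $R$ be the largest element of $\{n,2n,4n,\dots\}$ for which
some cube $B(x,R)$ with $|x|\leq R^5$ is not anchored for $\La\setminus A$. It exists
because $\La$ is finite. Fix such an $x$ and let $U_A=U_{x,R}$. By maximality of $R$,
the set $\La\setminus A$ is $2R$--regular. In both cases Proposition \ref{key} gives
$\|S_A^{n^3}1_{U_A}\|\leq\delta_n$ in $L^2(\mu_{[A]})$.

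Let $\cN$ be the event that $(\phi,A)$ is bad and $\phi\notin U_A$. On $\cN$, one of the cubes
$B=B(x,R)$ above contains at least $p|B|/6$ sites of $\cZ(\phi)$, but fewer than
$\beta|B|$ sites of $A\cup\La^c$. Given $\phi$, the sites of $\cZ(\phi)$ belong to $A\cup\La^c$
independently, each with probability at least $\theta$. By Chernoff's bound and
\eqref{theta}, for every $\phi$,
$$
\bbP(\cN\,|\,\phi)\leq\sum_{j\geq0}C(2^jn)^{5d}e^{-c(2^jn)^d}\leq Ce^{-cn}.
$$
For $f,g\geq0$ of norm one in $L^2(\mu)$, Cauchy--Schwarz now gives
$$
\langle g,T_0f\rangle_\mu\leq\bbE\,\langle g1_{U_A},S_A^{n^3}f\rangle_{\mu_{[A]}}
+\bbE\big[g\,1_\cN\,S_A^{n^3}f\big]\leq\delta_n+Ce^{-cn/2}.\qedhere
$$
\end{proof}

\subsection{Local coalescence}
An \emph{epoch} consists of $k=\lceil(\log n)^2\rceil$ rounds. For large $n$,
information travels a distance at most $k(2n^3+1)<n^4$ during an epoch.

\begin{Lemma}\label{good}
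Suppose that two coupled copies are both good at $z$ after the first stage of the
first round of an epoch. Then the conditional probability that they differ
somewhere in $B(z,n^4)$ at the end of the epoch tends to $0$ as $n\to\infty$,
uniformly in $\La$, in $z$ and in the two good pairs.
\end{Lemma}

\begin{proof}
Take $z=0$ and $B=B(0,2n^4)$. Replace $\La$ by $\La\cap B$, and set all heights
outside $B$ to zero. This does not affect the outcome in $B(0,n^4)$.

Call $A$ \emph{dense} if $B(x,n)$ is anchored for $\La\setminus A$ for every $x\in B$.
Call $(\phi,A)$ \emph{tame} if $A$ is dense and $\phi\notin U_*$. Both initial pairs are
tame. A quantity is \emph{negligible} if it decays faster than every power of $n$.

\smallskip\emph{Step 1: tameness persists.}
For dense $A$, let $\Phi_A$ be the output of the second stage started from the zero
configuration. We use the same noise for all $A$. By Lemma \ref{forget}, up to an event of
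negligible probability, $\Phi_A$ equals the output from any given $\phi$ such that
$(\phi,A)$ is tame. By Lemma \ref{eq}(b), the same holds for an initial condition with law
$\mu_{[A]}$, independent of the noise. Hence the law of $\Phi_A$ is at negligible distance
from $\mu_{[A]}$.

By Lemma \ref{eq}(a), the next frozen set obtained from a sample of $\mu_{[A]}$
dominates Bernoulli percolation on $\La$ with parameter $p\theta>\beta$. So a tame pair is
followed by a tame pair, except with negligible probability.

\smallskip\emph{Step 2: one discrepancy.}
Let $A$ be dense, $x\in\La\setminus A$ and $A'=A\cup\{x\}$. We claim that, for large $n$,
\begin{equation}\label{one}
\bbE\,|\cZ(\Phi_A)\,\triangle\,\cZ(\Phi_{A'})|\leq3\chi/p+1 .
\end{equation}
Write $\nu=\mu_{[A]}$, $\nu'=\mu_{[A']}=\nu(\cdot\,|\,\phi_x=0)$ and $\nu^+=\nu(\cdot\,|\,\phi_x\geq0)$.
By FKG, $\nu^+$ dominates both $\nu$ and $\nu'$. We can therefore sample
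$\phi^+\sim\nu^+$, $\phi\sim\nu$ and $\phi'\sim\nu'$ so that $\phi^+\geq\phi$ and $\phi^+\geq\phi'$.

Run the sweeps for these three measures with the same noise. For $\nu^+$, only
Poisson points with $h\geq0$ are used at $x$. The three laws and the two inequalities
are preserved. At the end,
$$
|\cZ(\phi)\triangle\cZ(\phi')|\leq\sum_y\big(2\si_y(\phi^+)-\si_y(\phi)-\si_y(\phi')\big).
$$
The mean of the right side is
$$
\sum_y\Big[2\,\frac{\cov_\nu(1_{\{\phi_x\geq0\}},\si_y)}{\nu(\phi_x\geq0)}
-\frac{\cov_\nu(I_x,\si_y)}{\nu(I_x)}\Big]\leq\frac{3\chi}p .
$$
Here we used Proposition \ref{chi} and the fact that $\si_x-1_{\{\phi_x\geq0\}}$ and
$\si_x+I_x$ are increasing. By Step 1, the final $\phi,\phi'$ equal $\Phi_A,\Phi_{A'}$ except
with negligible probability. Since $|B|$ is polynomial in $n$, \eqref{one} follows.

\smallskip\emph{Step 3: path coupling} \cite{BD}.
Two dense sets $A,A'$ are joined, through $A\cup A'$, by $|A\triangle A'|$ one--site
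changes among dense sets. Let $A_j,A_j'$ be the frozen sets of the two copies in
round $j$. The first stage uses common coins, so Step 1, \eqref{one} and
\eqref{theta} give, for $j<k$,
$$
\bbE|A_{j+1}\triangle A'_{j+1}|\leq\tfrac12\,\bbE|A_j\triangle A'_j|+\text{(negligible)}.
$$
Since $2^{-k}|B|\to0$, with probability tending to one $A_k=A_k'$ and both pairs are tame
in round $k$. A last application of Lemma \ref{forget} ends the proof.
\end{proof}

\subsection{Conclusion}
Fix $\eta>0$ such that $2\cdot5^d\eta^{1/3}\leq1/2$. Then fix $n$ so large that the
quantities in Lemmas \ref{bad} and \ref{good} are at most $\eta$. Run two coupled
copies from independent samples of $\mu$, and let $\phi(j),\phi'(j)$ be their states
after $j$ epochs.

Suppose that $\phi(N)\neq\phi'(N)$. Tracing a disagreement backwards, we find sites
$x_1,\dots,x_N\in\La$ with $|x_j-x_{j-1}|\leq n^4$ and $\phi_{x_j}(j)\neq\phi'_{x_j}(j)$. Let
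$z_j$ be a point of $n^4\bbZ^d$ nearest to $x_j$, chosen by a fixed rule. There are at
most $|\La|5^{dN}$ possible sequences $(z_j)$. In each epoch $j$ one of the following occurs:
\begin{enumerate}
\item the first copy is bad at $z_j$ in the first round;
\item the second copy is bad at $z_j$ in the first round;
\item both are good at $z_j$ in the first round, yet they differ in $B(z_j,n^4)$ at the end.
\end{enumerate}

Fix a sequence $(z_j)$ and a set $J\subset\{1,\dots,N\}$. By Lemma \ref{good} and the
Markov property, (3) occurs for all $j\in J$ with probability at most $\eta^{|J|}$.
The probability that (1) occurs for all $j\in J$ is $\langle1,\Pi1\rangle_\mu$, where $\Pi$ is a
product of the operators $T_{z_j}$, $j\in J$, and of powers of $T$. By Lemma
\ref{bad} it is also at most $\eta^{|J|}$. The same holds for (2). One of the three
alternatives occurs at least $N/3$ times, so
$$
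\bbP\big(\phi(N)\neq\phi'(N)\big)\leq3\,|\La|\,5^{dN}2^N\eta^{N/3}\leq3\,|\La|\,2^{-N}.
$$

Let $f$ be bounded, with $\mu(f)=0$ and $\mu(f^2)=1$. Since $\phi'(N)$ is independent of $\phi(0)$,
\begin{align*}
\langle f,Tf\rangle^{kN}\leq\langle f,T^{kN}f\rangle
&=\bbE\big[f(\phi(0))\big(f(\phi(N))-f(\phi'(N))\big)\big]\\
&\leq6\|f\|^2_\infty|\La|\,2^{-N}.
\end{align*}
Taking $N$--th roots and letting $N\to\infty$ removes the dependence on $\La$:
\begin{equation}\label{Tgap}
0\leq T\leq2^{-1/k}\qquad\text{on centered functions in }L^2(\mu).
\end{equation}
By Lemma \ref{comp}, $\gap(\La)\geq(1-2^{-1/k})/(3n^3)$. This proves Theorem \ref{th1}. \qed

\medskip

For Theorem \ref{th4} we may assume $\ell\geq1$. Let $j$ be the largest integer with
$2j(2n^3+1)<\ell$. Given the initial condition, the values of $f$ and $g$ after $j$ rounds
depend on disjoint parts of the noise. Thus $T^j(fg)=T^jf\cdot T^jg$, and \eqref{Tgap} gives
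$$
|\cov(f,g)|=|\cov(T^jf,T^jg)|\leq2^{-2j/k}\sqrt{\var(f)\var(g)} .
$$
This proves Theorem \ref{th4}. \qed

\section{Further results in dimension two}\label{two}

In this section $d=2$, $\La=\La_L$ and $Y(\phi)=L^{-1}\sum_x\phi_x$.

\subsection{Proof of Theorem \ref{th2}}
We use exponentials of $Y$ as test functions, as in \cite{BM} and
\cite[Section 5.1]{CMT}, together with the iteration of Aida and Stroock
\cite{AiS}. By \eqref{K}, the logarithmic moment generating function of $q_s$ has
second derivative at most $K$. Therefore
$\var_{q_s}(e^{\lambda h})\leq K\lambda^2q_s(e^{2\lambda h})$ for all $\lambda$. Summing over the $L^2$ sites,
$$
\cE(e^{aY/2},e^{aY/2})\leq\tfrac14Ka^2\mu(e^{aY}),\qquad a\geq0 .
$$
Now take $a=\sqrt{\gap(\La_L)/K}$. This is bounded, since functions of a single height
show that $\gap\leq1$. With $a_j=2^{-j}a$, the definition of the gap yields
$$
\mu(e^{a_jY})\leq(1-4^{-j-1})^{-1}\mu(e^{a_{j+1}Y})^2,\qquad j\geq0 .
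$$
Iterating gives $\log\mu(e^{aY})\leq a\mu(Y)+1$.

By Holley's inequality, $\mu$ is dominated by the unpinned field with boundary value
$C\log L$, conditioned to be positive. Its unconditioned variances are $O(\log L)$, so for large
$C$ the conditioning has probability at least $1/2$. Hence $\mu(Y)\leq CL\log L$, and
\begin{equation}\label{up}
\log\mu(e^{aY})\leq CL\log L .
\end{equation}

On the other hand, let $u=(a/L)G_\La1\geq0$. For every interface $\psi$,
$$
-H(u+\psi)+aY(u+\psi)=-H(\psi)+\tfrac12aY(u),\qquad\tfrac12aY(u)\geq c_0a^2L^2,
$$
with $c_0>0$ universal. Integrating only over $\phi=u+\psi$ with $\psi>0$ on $\La$,
$$
\log\mu(e^{aY})\geq c_0a^2L^2-\log(Z^\e_\La/Z^0_\La)=\big(c_0a^2-F(\e)+o(1)\big)L^2 .
$$
Comparison with \eqref{up} gives $\limsup_L\gap(\La_L)\leq KF(\e)/c_0$. The last
assertion of the theorem follows from this and Theorem \ref{th1}. \qed

\subsection{Proof of Theorem \ref{th3}}
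Keeping only the horizontal edges in $H$ shows that $Z^0_D\leq C^{|D|}$ for every $D$.
Hence $Z_\La\leq e^{CL^2}$. It follows that each of the events
$$
\{\phi\geq\wedge\},\qquad\{\phi\equiv0\},\qquad U=\{\wedge-1<\phi<\wedge\text{ on }\La\}
$$
has probability at least $e^{-C_1L^2}$.

\smallskip\emph{Upper bound.}
Let $\nu^+=\mu(\cdot\,|\,\phi\geq\wedge)$. Let $\nu^-$ be its mirror image if there is no wall, and
$\mu(\cdot\,|\,\phi\equiv0)$ otherwise. Couple the dynamics using common clocks and
Poisson processes. The copies $\phi^\pm$ started from $\nu^\pm$ enclose the copy started
from any admissible $\xi$.

By Theorem \ref{th1}, the densities of $\phi^\pm(t)$ are within $e^{C_1L^2-\gamma t}$ of $1$
in $L^2(\mu)$. With Lemma \ref{eq}(b) this gives
$\bbE[\phi^+_x(t)-\phi^-_x(t)]\leq Ce^{C_1L^2-\gamma t}$. If $\phi^+(2t)\neq\phi^-(2t)$, then
during $[t,2t]$ either some clock did not ring, or some update gave different values in the two
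copies. By \eqref{coal} this has probability at most
$$
L^2e^{-t}+CL^2t\,e^{C_1L^2-\gamma t}.
$$
For $t=2C_1L^2/\gamma$ this tends to $0$, and so does the distance between $\mu$ and the law of
$\phi^+(2t)$. Hence $\tmix\leq2t$ for large $L$.

\smallskip\emph{Lower bound.}
We use Davies' conjugation method \cite{D}. For large $L$ we have $Y\geq2c_1L^2$ on $U$,
with $c_1>0$ universal. By Lemma \ref{eq}(b), the event $U'=\{Y\leq c_1L^2\}$ has probability
tending to one. Fix $a=(C_1+1)/c_1$. By Cauchy--Schwarz and \eqref{K},
$$
\|e^{aY}Q_xe^{-aY}\|\leq\sup_s\big[q_s(e^{2ah/L})\,q_s(e^{-2ah/L})\big]^{1/2}\leq e^{2Ka^2/L^2}.
$$
Expanding $P_t=e^{-L^2t}\exp(t\sum_xQ_x)$, we obtain
$\|e^{aY}P_te^{-aY}\|\leq e^{3Ka^2t}$ for large $L$. Therefore
$$
\frac{\langle1_U,P_t1_{U'}\rangle_\mu}{\mu(U)}\leq\exp\big(C_1L^2-ac_1L^2+3Ka^2t\big)\leq e^{-L^2/2}
$$
whenever $t\leq L^2/(6Ka^2)$. For each such $t$, some $\xi\in U$ satisfies
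$P_t(\xi,U')\leq e^{-L^2/2}$. Since $0\leq\xi\leq\wedge$, we conclude that $\tmix\geq L^2/(6Ka^2)$. \qed

\begin{thebibliography}{99}

\bibitem{AiS} S. Aida, D. Stroock, \emph{Moment estimates derived from Poincar\'e and
logarithmic Sobolev inequalities}, Math. Res. Lett. 1 (1994).

\bibitem{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum
problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem{AS} O. Angel, Y. Spinka, \emph{Pairwise optimal coupling of multiple random
variables}, arXiv preprint (2019).

\bibitem{BM} T. Bodineau, F. Martinelli, \emph{Some new results on the kinetic Ising
model in a pure phase}, J. Stat. Phys. 109 (2002).

\bibitem{BB} E. Bolthausen, D. Brydges, \emph{Localization and decay of correlations for
a pinned lattice free field in dimension two}, IMS Lecture Notes Monogr. Ser. 36 (2001).

\bibitem{BDZ} E. Bolthausen, J.-D. Deuschel, O. Zeitouni, \emph{Absence of a wetting
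transition for a pinned harmonic crystal in dimensions three and larger},
J. Math. Phys. 41 (2000).

\bibitem{BV} E. Bolthausen, Y. Velenik, \emph{Critical behavior of the massless free
field at the depinning transition}, Comm. Math. Phys. 223 (2001).

\bibitem{BD} R. Bubley, M. Dyer, \emph{Path coupling: a technique for proving rapid
mixing in Markov chains}, FOCS 1997.

\bibitem{CLMST} P. Caputo, H. Lacoin, F. Martinelli, F. Simenhaus, F. L. Toninelli,
\emph{Polymer dynamics in the depinned phase: metastability with logarithmic barriers},
Probab. Theory Related Fields 153 (2012).

\bibitem{CMT} P. Caputo, F. Martinelli, F. L. Toninelli, \emph{On the approach to
equilibrium for a polymer with adsorption and repulsion}, Electron. J. Probab. 13
(2008), 213--258.

\bibitem{CV} P. Caputo, Y. Velenik, \emph{A note on wetting transition for gradient
fields}, Stochastic Process. Appl. 87 (2000).

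\bibitem{CFYZ} X. Chen, W. Feng, Y. Yin, X. Zhang, \emph{Rapid mixing of Glauber dynamics
via spectral independence for all degrees}, FOCS 2021.

\bibitem{CE} Y. Chen, R. Eldan, \emph{Localization schemes: a framework for proving
mixing bounds for Markov chains}, FOCS 2022.

\bibitem{CM} L. Coquille, P. Mi{\l}o\'s, \emph{Note on Bolthausen--Deuschel--Zeitouni's
paper on the absence of a wetting transition for a pinned harmonic crystal in
dimensions three and larger}, arXiv:1703.01479.

\bibitem{D} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat
kernels}, Amer. J. Math. 109 (1987).

\bibitem{FGV} T. Fattler, M. Grothaus, R. Vo{\ss}hall, \emph{Construction and analysis of
a sticky reflected distorted Brownian motion}, Ann. Inst. H. Poincar\'e Probab.
Statist. 52 (2016).

\bibitem{GG} S. Ganguly, R. Gheissari, \emph{Cutoff for the Glauber dynamics of the
lattice free field}, Probab. Math. Phys. 4 (2023).

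\bibitem{GG2} S. Ganguly, R. Gheissari, \emph{Polynomial mixing for 2D Ising with plus
boundary conditions}, arXiv:2611.31180.

\bibitem{HF} D. A. Huse, D. S. Fisher, \emph{Dynamics of droplet fluctuations in pure and
random Ising systems}, Phys. Rev. B 35 (1987).

\bibitem{IV} D. Ioffe, Y. Velenik, \emph{A note on the decay of correlations under
$\delta$--pinning}, Probab. Theory Related Fields 116 (2000).

\bibitem{L} H. Lacoin, \emph{The scaling limit of polymer pinning dynamics and a one
dimensional Stefan freezing problem}, Comm. Math. Phys. 331 (2014).

\bibitem{LT} H. Lacoin, A. Teixeira, \emph{A mathematical perspective on metastable
wetting}, Electron. J. Probab. 20 (2015).

\bibitem{LS} T. M. Liggett, J. E. Steif, \emph{Stochastic domination: the contact process,
Ising models and FKG measures}, Ann. Inst. H. Poincar\'e Probab. Statist. 42 (2006).

\bibitem{P} C. J. Preston, \emph{A generalization of the FKG inequalities},
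Comm. Math. Phys. 36 (1974).

\bibitem{V06} Y. Velenik, \emph{Localization and delocalization of random interfaces},
Probab. Surv. 3 (2006).

\bibitem{V09} Y. Velenik, \emph{Wetting of gradient fields: pathwise estimates},
Probab. Theory Related Fields 143 (2009).

\bibitem{W} D. B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov
chains}, Ann. Appl. Probab. 14 (2004).

\bibitem{Y} S. Yang, \emph{Cutoff for polymer pinning dynamics in the repulsive phase},
Ann. Inst. H. Poincar\'e Probab. Statist. 57 (2021).

\end{thebibliography}

\end{document}
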